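\documentclass{amsart}

\usepackage{enumerate}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\II}{I\!I}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ind}{\operatorname{ind}}
\newcommand{\ACS}{\operatorname{ACS}}

\newtheorem{theorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Intrinsic and robust index bounds]{Intrinsic and robust index bounds for immersed minimal hypersurfaces}
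\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a pointwise curvature condition on a closed Riemannian manifold, of any dimension at least four, under which the index of every closed, two-sided, immersed minimal hypersurface is at least a fixed multiple of its first Betti number. The condition is open in the $C^2$ topology, and the constant is locally uniform. It is satisfied by all manifolds with non-negative sectional and positive Ricci curvature, by all manifolds with $\Ric_k>0$ for $k$ at most half the dimension, and by all manifolds satisfying the extrinsic condition of Ambrozio-Carlotto-Sharp. It cannot be replaced with positive Ricci curvature.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed, connected Riemannian manifold of dimension $n+1$, and let $\Sigma\to M$ be a closed, immersed, minimal hypersurface. The Morse index $\Ind(\Sigma)$ is the number of negative eigenvalues of the Jacobi operator of $\Sigma$. When $M$ is positively curved, one expects it to control the first real Betti number $b_1(\Sigma)$. For embedded hypersurfaces this expectation has a precise form (see \cite{Neves14,ACS18}):

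\begin{conjecture}[Marques-Neves-Schoen]
If $\dim M\geq 3$ and $\Ric>0$, then there is $c>0$ such that $\Ind(\Sigma)\geq c\, b_1(\Sigma)$ for every closed, embedded, orientable minimal hypersurface $\Sigma\subset M$.
\end{conjecture}

Following work of Ros \cite{Ros06} on flat $3$-tori and of Savo \cite{Savo10} on round spheres, Ambrozio, Carlotto, and Sharp \cite{ACS18} proved such a bound when $M$ lies isometrically in some $\R^d$ in such a way that a certain expression in the second fundamental form, the \emph{$\ACS$ quantity} \eqref{E:ACS}, is negative. Symmetric spaces of compact type were treated by Mendes-Radeschi \cite{MR20} and Kajigaya-Kunikawa \cite{KK24}. For $n\leq 6$, Song \cite{Song23} obtained an affine bound for embedded hypersurfaces, with a constant that depends on their area. For $n=2$, Caniato \cite{Caniato26} has recently proved the linear bound for all orientable two-sided immersions, assuming only positive scalar curvature. His proof uses the Riemann-Roch and Gauss-Bonnet theorems.

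Our starting point is the main theorem of Gorodski, Mendes, and Radeschi \cite{GMR}: if $(M,g)$ has an isometric immersion into $\R^d$ with $\ACS<0$ and image in a sphere, then a linear index bound holds for all closed \emph{immersed} minimal hypersurfaces of all metrics $C^{2,\lambda}$-close to $g$. That hypothesis has been verified for certain isoparametric submanifolds and symmetric spaces \cite{GMR,Chen26}. We replace it with a much weaker one, which involves only the curvature tensor of $M$.

Given an orthonormal basis $N,e_1,\ldots,e_n$ of a tangent space of $M$, and numbers $s_1,\ldots,s_n\geq 0$, put
\begin{equation}
\label{E:R}
\RR=\Big(\sum_i s_i^2\Big)\Ric(N,N)+\sum_{i<j}(s_i+s_j)^2\sec(e_i\wedge e_j).
\end{equation}
An inequality such as $\RR>0$ or $\RR\geq\kappa$ is understood to hold for all such bases, and all $s_i\geq0$ with $\sum_i s_i^2=1$.

\begin{maintheorem}
\label{MT:main}
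For every $n\geq 3$ and $\Lambda\geq 1$ there is $c=c(n,\Lambda)>0$ with the following property. If $(M^{n+1},g)$ satisfies
\[
\RR\geq \Lambda^{-1},\qquad |\sec|\leq\Lambda,\qquad \operatorname{inj}\geq\Lambda^{-1},\qquad \operatorname{diam}\leq\Lambda,
\]
then every closed, two-sided, immersed minimal hypersurface $\Sigma\to M$ satisfies
\[
\Ind(\Sigma)\geq c\, b_1(\Sigma).
\]
\end{maintheorem}

Thus a linear bound holds in every closed manifold with $\RR>0$ and dimension at least four. There is no upper bound on the dimension, and no assumption on the volume or the curvature of $\Sigma$. The next result shows how large this class of manifolds is. Recall that $\Ric_k>0$ means that $\sum_{j=1}^k\sec(v\wedge v_j)>0$ for all orthonormal $v,v_1,\ldots,v_k$.

\begin{maintheorem}
\label{MT:examples}
Suppose that $\dim M\geq4$, and that one of the following holds:
\begin{enumerate}[a)]
\item $(M,g)$ has $\sec\geq 0$ and $\Ric>0$;
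\item $(M,g)$ has $\Ric_k>0$ for some $k\leq\frac12\dim M$;
\item $(M,g)$ has an isometric immersion into a Euclidean space with $\ACS<0$.
\end{enumerate}
Then $\RR>0$. Consequently there is $c>0$ such that $\Ind(\Sigma)\geq c\,b_1(\Sigma)$ for every smooth metric $g'$ in a $C^2$-neighbourhood of $g$, and every closed, two-sided, immersed minimal hypersurface $\Sigma\to (M,g')$.
\end{maintheorem}

Part (c) removes the sphere and the H\"older exponent from the theorem of \cite{GMR}. Part (a) covers every metric of positive sectional curvature, as well as a neighbourhood of every symmetric metric of compact type. To our knowledge, neither case was known for immersed hypersurfaces in general dimension. In contrast to \cite{GMR}, we do not compute the constant. Two-sidedness cannot be dropped from Theorem \ref{MT:main} (Remark \ref{R:onesided}), but it can be dropped in case (c), by a separate argument (Proposition \ref{P:onesided}).

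One would like to assume only $\Ric>0$ in Theorem \ref{MT:main}. For immersed hypersurfaces this is impossible. M\'aximo, Reiser, and Semola \cite{MRS} found index one hypersurfaces with unbounded $b_1$ in a sequence of Ricci-positive manifolds, and by passing to covering spaces in an example of this kind one can keep the ambient metric fixed (Proposition \ref{P:Ricci}). So the immersed problem differs from the Conjecture, which we do not prove here. In terms of intermediate Ricci curvature, the immersed bound follows from $\Ric_k>0$ if $k\leq (n+1)/2$, and does not if $k=n$. This settles all $k$ when $\dim M=4$. We do not decide the remaining values of $k$ in higher dimensions, nor whether $c$ can be taken independent of $\Lambda$.

The proof of Theorem \ref{MT:main} has three ingredients. The first is a test function: the square root of the pointwise Gram matrix of a family of one-forms. It requires no trivialization of $TM$, and its second variation is controlled by $\RR$ (Proposition \ref{P:test}). Matrix-valued test functions built from holomorphic sections appear in \cite{BLY94}, and are used to bound the index in \cite{Caniato26}. Since our test function is not linear in the forms, the dimension count of \cite{Savo10,ACS18} is unavailable. Its substitute, and our second ingredient, is a commutator inequality (Proposition \ref{P:commutator}), related to the sum rules of Harrell-Stubbe \cite{HS97}. The third is an extremal inner product on the space of harmonic forms, modelled on John's ellipsoid, which sorts these forms according to the ball of $M$ where they concentrate.

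The first two ingredients are developed in Section \ref{S:bounds}, and Theorem \ref{MT:main} is proved in Section \ref{S:robust}. Section \ref{S:examples} contains the proof of Theorem \ref{MT:examples}. In Section \ref{S:limits} we discuss positive Ricci curvature and one-sided hypersurfaces.

\section{Index bounds}
\label{S:bounds}

In this section and the next, $M$ is as in Theorem \ref{MT:main}, and $\iota:\Sigma\to M$ is a closed minimal hypersurface with unit normal $N$ and shape operator $A$. We write $I=\Ind(\Sigma)$. This is the index of the quadratic form
\[
Q(f)=\int_\Sigma |\nabla f|^2-\big(|A|^2+\Ric(N,N)\big)f^2
\]
on $H^1(\Sigma)$, whose bilinear form we denote by $Q(\cdot,\cdot)$. If $f$ takes values in a Euclidean space, $Q(f)$ is the sum of the values of $Q$ on its components. Matrices and tensors carry the Frobenius norm $|\cdot|$, and differential forms their usual norm. The operator norm on $L^2(\Sigma)$ is denoted by $\|\cdot\|$.

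\subsection{Test functions}

Let $Z=(\zeta_1,\ldots,\zeta_m)$ be a family of Lipschitz one-forms on $\Sigma$. We regard it as a field of linear maps $Z(y):T_y\Sigma\to\R^m$, and for $v\in\R^m$ we write $Z^v=\sum_\alpha v_\alpha\zeta_\alpha$. Define
\[
F=F_Z=(ZZ^T)^{1/2},\qquad S=(Z^TZ)^{1/2}.
\]
Then $F$ is a function with values in the symmetric $m\times m$ matrices, $S$ is a symmetric endomorphism of $T\Sigma$, and $|F|=|S|=|Z|$. The first lemma is the infinitesimal form of Kittaneh's refinement \cite{Kittaneh86} of an inequality of Araki-Yamagami \cite{AY81}.

\begin{lemma}
\label{L:Kittaneh}
$F$ and $S$ are Lipschitz, and $|\nabla F|^2+|\nabla S|^2\leq 2|\nabla Z|^2$ almost everywhere.
\end{lemma}
\begin{proof}
Let $X,Y$ be symmetric matrices with eigenvalues $\lambda_i,\mu_j$ and orthonormal eigenbases $u_i,w_j$. Then
\[
\big|(X^2)^{1/2}-(Y^2)^{1/2}\big|^2=\sum_{i,j}(|\lambda_i|-|\mu_j|)^2\langle u_i,w_j\rangle^2\leq |X-Y|^2.
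\]
Write $Z$ as a matrix in a local orthonormal frame, and apply this to the values of
$\left(\begin{smallmatrix}0&Z\\ Z^T&0\end{smallmatrix}\right)$ at two points $y,z$. This gives
\[
|F(y)-F(z)|^2+|S(y)-S(z)|^2\leq 2|Z(y)-Z(z)|^2.
\]
Hence $F,S$ are Lipschitz. To finish, take a frame whose covariant derivative vanishes at $y$, and let $z\to y$ along each of $n$ orthogonal directions.
\end{proof}

\begin{lemma}
\label{L:algebra}
Let $0\leq\tau\leq\binom n2^{-1}$, let $s\in\R^n$, and put $w_{ij}=(s_i+s_j)^2+\tau(s_i-s_j)^2$. Then every symmetric traceless $n\times n$ matrix $A$ satisfies
\[
\sum_{i<j}w_{ij}(A_{ij}^2-A_{ii}A_{jj})\leq |s|^2|A|^2.
\]
\end{lemma}
\begin{proof}
Since $w_{ij}\leq 2|s|^2$ for $i\neq j$, we have $\sum_{i<j}w_{ij}A_{ij}^2\leq|s|^2\sum_{i\neq j}A_{ij}^2$. For the diagonal terms, set $a_i=A_{ii}$ and $b_{ij}=s_ia_j+s_ja_i$. Using $\sum_i a_i=0$, we find
\begin{gather*}
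-\sum_{i<j}w_{ij}a_ia_j=2\sum_i s_i^2a_i^2-(1-\tau)\langle s,a\rangle^2,\\
\sum_{i<j}b_{ij}^2=|s|^2|a|^2+\langle s,a\rangle^2-2\sum_is_i^2a_i^2,\qquad \sum_{i<j}b_{ij}=-\langle s,a\rangle .
\end{gather*}
Therefore, by the Cauchy-Schwarz inequality,
\[
-\sum_{i<j}w_{ij}a_ia_j=|s|^2|a|^2-\sum_{i<j}b_{ij}^2+\tau\Big(\sum_{i<j}b_{ij}\Big)^2\leq|s|^2|a|^2. \qedhere
\]
\end{proof}

\begin{proposition}
\label{P:test}
There is $\tau=\tau(n,\Lambda)>0$ such that every finite family $Z$ of Lipschitz one-forms satisfies
\[
Q(F_Z)+\tau\int_\Sigma\big(|\nabla|Z||^2+|Z|^2\big)\leq 2\int_\Sigma\big(|dZ|^2+|\delta Z|^2\big).
\]
\end{proposition}
\begin{proof}
At each point, let $e_1,\ldots,e_n$ be an orthonormal eigenbasis of $S$, with eigenvalues $s_i\geq0$. Denote by $K^\Sigma_{ij}$ and $K_{ij}$ the sectional curvatures of $e_i\wedge e_j$ in $\Sigma$ and in $M$. The Bochner formula, summed over the family, reads
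\begin{equation}
\label{E:Bochner}
\int_\Sigma|\nabla Z|^2=\int_\Sigma\Big(|dZ|^2+|\delta Z|^2-\sum_{i<j}(s_i^2+s_j^2)K^\Sigma_{ij}\Big).
\end{equation}
Integrating by parts and commuting covariant derivatives gives the Berger-Ebin identity \cite{BE69} for symmetric tensors:
\[
\int_\Sigma\Big(\sum_{i,j,k}\nabla_kS_{ij}\nabla_iS_{kj}-|\operatorname{div}S|^2\Big)=-\int_\Sigma\sum_{i<j}(s_i-s_j)^2K^\Sigma_{ij}.
\]
The integrand on the right is a contraction of $S\otimes S$ with the curvature tensor. So this identity, like \eqref{E:Bochner}, extends from smooth to Lipschitz tensors by approximation in $H^1$. Its left side is at most $\int|\nabla S|^2$, whence
\begin{equation}
\label{E:BE}
-\int_\Sigma|\nabla S|^2\leq\int_\Sigma\sum_{i<j}(s_i-s_j)^2K^\Sigma_{ij}.
\end{equation}

Let $\tau$ be the smaller of $\binom n2^{-1}$ and $(\Lambda+n\Lambda^2)^{-1}$. By Lemma \ref{L:Kittaneh}, we have $|\nabla F|^2+\tau|\nabla S|^2\leq 2|\nabla Z|^2-(1-\tau)|\nabla S|^2$. Since $2(s_i^2+s_j^2)-(1-\tau)(s_i-s_j)^2=w_{ij}$, formulas \eqref{E:Bochner} and \eqref{E:BE} yield
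\[
\int_\Sigma\big(|\nabla F|^2+\tau|\nabla S|^2\big)\leq 2\int_\Sigma\big(|dZ|^2+|\delta Z|^2\big)-\int_\Sigma\sum_{i<j}w_{ij}K^\Sigma_{ij}.
\]
Now insert the Gauss equation $K^\Sigma_{ij}=K_{ij}+A_{ii}A_{jj}-A_{ij}^2$, and use Lemma \ref{L:algebra} together with $|s|=|F|$. We obtain
\[
Q(F)+\int_\Sigma\Big(\tau|\nabla S|^2+\RR+\tau\sum_{i<j}(s_i-s_j)^2K_{ij}\Big)\leq 2\int_\Sigma\big(|dZ|^2+|\delta Z|^2\big),
\]
with $\RR$ evaluated on $N$, $e_i$, $s_i$. Finally, $|\nabla S|\geq|\nabla|S||=|\nabla|Z||$, and the two curvature terms add up to at least $(\Lambda^{-1}-\tau n\Lambda)|Z|^2\geq\tau|Z|^2$.
\end{proof}

The other property of $F_Z$ that we need comes from the fact that its rank is at most $n$, however large the family is.

\begin{lemma}
\label{L:Schur}
Let $H\geq0$ be a bounded, measurable, symmetric function on $\Sigma\times\Sigma$. The operator $T$ on $L^2(\Sigma)$ with kernel $H(y,z)\langle F_Z(y),F_Z(z)\rangle$ satisfies
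\[
\|T\|\leq n\sup_{y\in\Sigma}\ \sup_{|v|=1}\int_\Sigma H(y,z)\,|Z^v(z)|^2\,dz.
\]
\end{lemma}
\begin{proof}
Write $F=\sum_i s_i\,v_iv_i^T$ at each point, with $s_i>0$ and at most $n$ orthonormal vectors $v_i\in\R^m$. Then $\langle F(y),F(z)\rangle=\sum_{i,j}s_i(y)s_j(z)\langle v_i(y),v_j(z)\rangle^2\geq0$. Put
\[
P(y,z)=\sum_{i,j}s_j(z)^2\langle v_i(y),v_j(z)\rangle^2=\sum_i|Z^{v_i(y)}(z)|^2.
\]
The arithmetic-geometric mean inequality gives
\[
2|f(y)f(z)|\,\langle F(y),F(z)\rangle\leq f(y)^2P(y,z)+f(z)^2P(z,y).
\]
Hence $|\langle f,Tf\rangle|\leq\iint f(y)^2H(y,z)P(y,z)\,dz\,dy$, and the claim follows because $T$ is self-adjoint.
\end{proof}

\subsection{A commutator inequality}

For a bounded self-adjoint operator $\Gamma$ on a Hilbert space, let
\[
\tr_I(\Gamma)=\sup\Big\{\sum_{i=1}^I\langle f_i,\Gamma f_i\rangle\ \Big|\ f_1,\ldots,f_I\text{ orthonormal}\Big\}.
\]
This quantity is subadditive in $\Gamma$, and is at most $I\|\Gamma\|$. If $\Gamma$ is compact and non-negative, it is the sum of the $I$ largest eigenvalues.

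Fix a smooth map $x=(x_1,\ldots,x_d):\Sigma\to\R^d$. Viewing each $x_a$ as a multiplication operator on $L^2(\Sigma)$, set
\[
\LL\Gamma=\sum_a[x_a,[x_a,\Gamma]]=\sum_a\big(x_a^2\Gamma-2x_a\Gamma x_a+\Gamma x_a^2\big).
\]
On integral operators, $\LL$ multiplies the kernel by $|x(y)-x(z)|^2$.

\begin{proposition}
\label{P:commutator}
Let $F$ be a Lipschitz map from $\Sigma$ to a Euclidean space, and let $\Gamma\geq0$ be a bounded self-adjoint operator on $L^2(\Sigma)$ such that $\LL\Gamma$ has kernel $\langle F(y),F(z)\rangle$. Then
\[
-Q(F)\leq 2\max_\Sigma|\nabla x|^2\cdot\tr_I(\Gamma).
\]
\end{proposition}
\begin{proof}
Adding $t\cdot\operatorname{Id}$ to $\Gamma$ leaves $\LL\Gamma$ unchanged and adds $tI$ to $\tr_I(\Gamma)$. Letting $t\downarrow0$ at the end, we may therefore assume that $\Gamma$ has a bounded inverse.

Then $\langle\cdot,\Gamma^{-1}\cdot\rangle$ is an equivalent inner product on $L^2(\Sigma)$. Since $H^1(\Sigma)$ embeds compactly in $L^2(\Sigma)$, the form $Q$ can be diagonalized with respect to it, and has exactly $I$ negative eigenvalues $-\mu_1,\ldots,-\mu_I$. Let $\phi_1,\ldots,\phi_I\in H^1(\Sigma)$ be corresponding eigenfunctions, orthonormal for this inner product, and put $\psi_j=\Gamma^{-1}\phi_j$. For all $f\in H^1(\Sigma)$,
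\begin{equation}
\label{E:spectral}
Q(\phi_j,f)=-\mu_j\langle\psi_j,f\rangle,\qquad Q(f)\geq-\sum_j\mu_j\langle\psi_j,f\rangle^2 .
\end{equation}
The $\psi_k$ are orthonormal for $\langle\cdot,\Gamma\cdot\rangle$, so Bessel's inequality gives $\langle f,\Gamma f\rangle\geq\sum_k\langle f,\phi_k\rangle^2$ for all $f\in L^2(\Sigma)$. We apply in turn \eqref{E:spectral} to the components of $F$, Bessel's inequality to $x_a\psi_j$, and \eqref{E:spectral} to $x_a^2\phi_j$ and $x_a\phi_k$:
\begin{align*}
-Q(F)&\leq\sum_j\mu_j\langle\psi_j,(\LL\Gamma)\psi_j\rangle
=2\sum_{a,j}\mu_j\Big(\langle\psi_j,x_a^2\phi_j\rangle-\langle x_a\psi_j,\Gamma x_a\psi_j\rangle\Big)\\
&\leq2\sum_{a,j}\mu_j\langle\psi_j,x_a^2\phi_j\rangle-2\sum_{a,j,k}\mu_j\langle\psi_j,x_a\phi_k\rangle^2\\
&\leq2\sum_{a,k}\Big(Q(x_a\phi_k)-Q(\phi_k,x_a^2\phi_k)\Big)=2\sum_k\int_\Sigma|\nabla x|^2\phi_k^2.
\end{align*}
The functions $f_k=\Gamma^{-1/2}\phi_k$ are orthonormal in $L^2(\Sigma)$, and so $\sum_k\int\phi_k^2=\sum_k\langle f_k,\Gamma f_k\rangle\leq\tr_I(\Gamma)$.
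\end{proof}

We will estimate $\tr_I$ of a sum of almost orthogonal operators as follows.

\begin{lemma}
\label{L:sum}
Any finite family of non-negative trace class operators $T_k$ satisfies
\[
\tr_I\Big(\sum_kT_k\Big)\leq I\max_k\|T_k\|+\Big(I\sum_{k\neq l}\tr(T_kT_l)\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
We have $\sum_kT_k=WW^*$, where $W$ is the row operator with entries $T_k^{1/2}$. The block matrix $W^*W=(T_k^{1/2}T_l^{1/2})_{k,l}$ has the same non-zero eigenvalues. Its diagonal part has norm $\max_k\|T_k\|$. Its off-diagonal part has squared Hilbert-Schmidt norm $\sum_{k\neq l}\tr(T_kT_l)$, and $\tr_I$ is at most $\sqrt I$ times the Hilbert-Schmidt norm.
\end{proof}

\section{The intrinsic index bound}
\label{S:robust}

We now prove Theorem \ref{MT:main}. After rescaling $g$ and enlarging $\Lambda$, we may assume $\operatorname{diam}M\leq1$. The letters $C$ and $c$ stand for positive constants depending only on $n$ and $\Lambda$, which may change from line to line. For $p\in M$, let $\rho_p=\dist(p,\iota(\cdot))$, a function on $\Sigma$. If $B\subset M$ is an open ball, then $LB$ is the concentric ball with $L$ times its radius, $\int_B$ denotes integration over $\iota^{-1}(B)$, and $1_B$ is the characteristic function of $\iota^{-1}(B)$.

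\subsection{Preliminaries}

By the Rauch and Hessian comparison theorems, there is $r_0=r_0(n,\Lambda)\in(0,1)$, smaller than the injectivity radius, such that on every ball $B(p,r_0)$ the chart $\exp_p^{-1}$ distorts lengths by a factor of at most $2$, and $\operatorname{Hess}\big(\frac12\dist(p,\cdot)^2\big)\geq\frac56g$.

\begin{lemma}
\label{L:x}
There is a smooth map $x:\Sigma\to\R^d$, for some $d$, with $|\nabla x|\leq C$ and $|x(y)-x(z)|\geq c\dist(\iota(y),\iota(z))$.
\end{lemma}
\begin{proof}
By volume comparison, $M$ is covered by at most $C$ balls $B(p_i,r_0/2)$. Choose smooth $\eta_i:M\to[0,1]$, equal to $1$ on these balls, supported in $B(p_i,r_0)$, and with $|\nabla\eta_i|\leq C$. The map $X=(\eta_i,\eta_i\exp_{p_i}^{-1})_i$ has $|\nabla X|\leq C$. Let $p\in B(p_i,r_0/2)$ and $p'\in M$. If $p'\notin B(p_i,r_0)$, then $|X(p)-X(p')|\geq1\geq\dist(p,p')$. Otherwise
\[
\tfrac12\dist(p,p')\leq\big|\exp_{p_i}^{-1}p-\eta_i(p')\exp_{p_i}^{-1}p'\big|+|1-\eta_i(p')|\leq2|X(p)-X(p')|.
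\]
Take $x=X\circ\iota$.
\end{proof}

Next we combine Proposition \ref{P:test} with the standard Hardy inequality for minimal submanifolds, which requires $n\geq3$.

\begin{lemma}
\label{L:Hardy}
There is $\epsilon=\epsilon(n,\Lambda)\in(0,1)$ such that, for all $p\in M$ and all finite families $Z$ of Lipschitz one-forms,
\[
Q(F_Z)+8\epsilon^2\int_\Sigma\frac{|Z|^2}{\rho_p^2}\leq2\int_\Sigma\big(|dZ|^2+|\delta Z|^2\big).
\]
\end{lemma}
\begin{proof}
Write $\rho=\rho_p$. Since $\Sigma$ is minimal, $\frac12\Delta\rho^2\geq\frac56n\geq\frac52$ where $\rho<r_0$. As $|\nabla\rho|\leq1$, this gives $\Delta\log\rho\geq\frac12\rho^{-2}$ on $\{0<\rho<r_0\}$. Let $u$ be a Lipschitz function supported in $\{\rho<r_0\}$. We multiply by $u^2$ and integrate by parts. The finitely many zeros of $\rho$ produce no boundary term, because $n\geq3$. Thus $\frac12\int u^2\rho^{-2}\leq2\int|u||\nabla u|\rho^{-1}$, and so $\int u^2\rho^{-2}\leq16\int|\nabla u|^2$. Using a cut-off function, we get $\int u^2\rho^{-2}\leq C\int(|\nabla u|^2+u^2)$ for every Lipschitz $u$ on $\Sigma$. Apply this to $u=|Z|$, and use Proposition \ref{P:test}.
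\end{proof}

This value of $\epsilon$ is fixed for the rest of the section.

\subsection{Localizing harmonic forms}

Let $\HH$ be the space of harmonic one-forms on $\Sigma$, so that $\dim\HH=b_1(\Sigma)$. We may assume $\HH\neq0$. For each integer $k\geq0$, choose a maximal $2^{-k}$-separated subset of $M$, and let $\BB_k$ be the family of balls of radius $2^{-k}$ centered at its points. Each $\BB_k$ covers $M$. Let $\BB$ be the disjoint union of the $\BB_k$. For $B\in\BB$ of radius $r$, define a quadratic form on $\HH$ by
\[
q_B(\omega)=r^{-2-\epsilon}\int_B|\omega|^2 .
\]

\begin{lemma}
\label{L:John}
There is a positive definite quadratic form $q$ on $\HH$ such that $q\geq q_B$ for all $B\in\BB$, and the subspaces $\HH_B=\ker(q-q_B)$ span $\HH$. Only finitely many $\HH_B$ are non-zero. Moreover, for all $\omega\in\HH$, $p\in M$, and $s>0$,
\begin{equation}
\label{E:Morrey}
\int_{B(p,s)}\frac{|\omega|^2}{\rho_p^2}\leq Cs^\epsilon q(\omega).
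\end{equation}
\end{lemma}
\begin{proof}
Since $\iota$ is an immersion of a closed manifold, the volume of $\iota^{-1}(B)$ is $O(r^n)$, with a constant depending on $\Sigma$. As $n>2+\epsilon$ and $\HH$ is a finite-dimensional space of smooth forms, $q_B\to0$ uniformly as $r\to0$. So the set of quadratic forms that dominate all $q_B$ is non-empty and closed. Its elements are positive definite, because $\BB_0$ covers $M$. Let $q$ be an element of least trace with respect to the $L^2$ inner product. For all but finitely many $B$ we have $q-q_B\geq q/2$, and then $\HH_B=0$.

Suppose that a linear functional $\ell\neq0$ vanishes on every $\HH_B$. For each $B$ there is then $t_B>0$ with $q-q_B\geq t_B\ell^2$. By the last sentence of the previous paragraph, a single $t>0$ works for all $B$. Then $q-t\ell^2$ dominates all $q_B$ and has smaller trace than $q$, a contradiction.

By volume comparison, any ball $B(p,s)$ is covered by at most $C$ balls of $\BB$ with radius comparable to $\min(s,1)$. Therefore $\int_{B(p,s)}|\omega|^2\leq Cs^{2+\epsilon}q(\omega)$. Summing over dyadic annuli around $p$ gives \eqref{E:Morrey}.
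\end{proof}

Put $m_B=\dim\HH_B$, $m_k=\sum_{B\in\BB_k}m_B$, and $m=\sum_km_k$. Then
\begin{equation}
\label{E:m}
b_1(\Sigma)\leq m<\infty.
\end{equation}
From now on we discard from $\BB$ the balls with $m_B=0$. A form in $\HH_B$ is concentrated at the location and scale of $B$, and this allows us to cut it off.

\begin{lemma}
\label{L:cutoff}
There is $L=L(n,\Lambda)>1$ such that, for each $B\in\BB$, of radius $r$, there is a family $Z_B$ of $m_B$ Lipschitz one-forms vanishing outside $\iota^{-1}(LB)$ with the following properties:
\begin{enumerate}[a)]
\item The function $F_B=F_{Z_B}$ satisfies $Q(F_B)\leq-\epsilon^2m_B$.
\item $\int_{B(p,s)}\rho_p^{-2}|Z_B^v|^2\leq C(s/r)^\epsilon$ for all $p\in M$, $s>0$, and unit $v\in\R^{m_B}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ be a $q$-orthonormal basis of $\HH_B$, and let $\rho=\rho_o$, where $o$ is the center of $B$. Define
\[
\chi=\big(\min\{1,(r/\rho)^{\epsilon}\}-L^{-\epsilon}\big)_+,\qquad Z_B=r^{-\epsilon/2}\chi E .
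\]
Part (b) follows from \eqref{E:Morrey}, because $0\leq\chi\leq1$.

A harmonic form $\omega$ satisfies $|d(\chi\omega)|^2+|\delta(\chi\omega)|^2=|\nabla\chi|^2|\omega|^2$. Also, $|\nabla\chi|\leq\epsilon(\chi+L^{-\epsilon})\rho^{-1}1_{LB}$ almost everywhere. Hence, by \eqref{E:Morrey},
\begin{align*}
2\int_\Sigma\big(|dZ_B|^2+|\delta Z_B|^2\big)
&\leq4\epsilon^2\int_\Sigma\frac{|Z_B|^2}{\rho^2}+4\epsilon^2L^{-2\epsilon}r^{-\epsilon}\int_{LB}\frac{|E|^2}{\rho^2}\\
&\leq4\epsilon^2\int_\Sigma\frac{|Z_B|^2}{\rho^2}+CL^{-\epsilon}m_B,
\end{align*}
with $C$ independent of $L$. On the other hand, since $q_B=q$ on $\HH_B$,
\[
\int_\Sigma\frac{|Z_B|^2}{\rho^2}\geq(1-L^{-\epsilon})^2r^{-2-\epsilon}\int_B|E|^2=(1-L^{-\epsilon})^2m_B .
\]
Lemma \ref{L:Hardy} now gives $Q(F_B)\leq\big(CL^{-\epsilon}-4\epsilon^2(1-L^{-\epsilon})^2\big)m_B$. This implies (a) once $L$ is large enough.
\end{proof}

\subsection{Summing over all scales}

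Let $F=(F_B)_{B\in\BB}$, a Lipschitz map into a direct sum of matrix spaces, and let $\LL$ be defined by the map $x$ of Lemma \ref{L:x}.

\begin{lemma}
\label{L:Gamma}
There is a bounded self-adjoint operator $\Gamma\geq0$ on $L^2(\Sigma)$ such that $\LL\Gamma$ has kernel $\langle F(y),F(z)\rangle$, and $\tr_I(\Gamma)\leq C(I+\sqrt{Im})$.
\end{lemma}
\begin{proof}
For $i\in\Z$, put
\[
H_i(y,z)=\int_{4^i}^{4^{i+1}}e^{-t|x(y)-x(z)|^2}\,dt .
\]
Outside the null set $\{\iota(y)=\iota(z)\}$ we have $\sum_iH_i=|x(y)-x(z)|^{-2}$. Writing $\rho=\dist(\iota(y),\iota(z))$, Lemma \ref{L:x} gives
\begin{equation}
\label{E:H}
H_i\leq3\cdot4^ie^{-c4^i\rho^2},\qquad H_i\leq C\rho^{-2}.
\end{equation}
For $B\in\BB_k$ and $j\in\Z$, let $T_{B,j}$ be the operator with kernel $H_{k+j}(y,z)\langle F_B(y),F_B(z)\rangle$, and let $T_{k,j}=\sum_{B\in\BB_k}T_{B,j}$. Gaussian kernels are positive semi-definite, hence $T_{B,j}\geq0$. Moreover $T_{B,j}=1_{LB}T_{B,j}1_{LB}$, and by volume comparison each point of $M$ lies in at most $C$ of the balls $LB$ with $B\in\BB_k$. We establish three estimates.

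First, the kernel of $T_{B,j}$ is continuous, so by Mercer's theorem $T_{B,j}$ is of trace class, with trace $3\cdot4^{k+j}\int|Z_B|^2$. Lemma \ref{L:cutoff}(b), applied to the ball $LB$, gives $\int|Z_B^v|^2\leq C4^{-k}$ for unit $v$. Thus
\begin{equation}
\label{E:trace}
\tr T_{B,j}\leq C4^jm_B .
\end{equation}

Second, we claim that
\begin{equation}
\label{E:norm}
\|T_{k,j}\|\leq C2^{-\epsilon|j|}.
\end{equation}
By the bounded overlap, it is enough to prove this for each $T_{B,j}$, and we use Lemma \ref{L:Schur}. If $j\leq0$, then $\int H_{k+j}(y,\cdot)|Z_B^v|^2\leq3\cdot4^{k+j}\int|Z_B^v|^2\leq C4^j$. If $j>0$, put $s=2^{-k-j}$, and split the integral into the regions $\{\rho<s\}$ and $\{2^{i-1}s\leq\rho<2^is\}$, $i\geq1$. By \eqref{E:H} and Lemma \ref{L:cutoff}(b),
\[
\int_\Sigma H_{k+j}(y,\cdot)|Z_B^v|^2\leq C\sum_{i\geq0}s^{-2}e^{-c4^i}(2^is)^2(2^{i+k}s)^\epsilon\leq C2^{-\epsilon j}.
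\]

Third, let $U\subset M$ be a ball of radius $s$. By \eqref{E:H}, the function $1_U(y)H_{k+j}(y,z)1_U(z)$ is at most $C\rho^{-2}$, and it vanishes unless $\rho<2s$. So Lemmas \ref{L:Schur} and \ref{L:cutoff}(b), together with the bounded overlap, give $\|1_UT_{k,j}1_U\|\leq C(2^ks)^\epsilon$. For $l>k$, this and \eqref{E:trace} imply
\begin{equation}
\label{E:cross}
\tr(T_{k,j}T_{l,j})\leq\sum_{B\in\BB_l}\|1_{LB}T_{k,j}1_{LB}\|\,\tr T_{B,j}\leq C2^{-\epsilon(l-k)}4^jm_l .
\end{equation}

Now put $\Gamma_j=\sum_kT_{k,j}$, a finite sum, and $\Gamma=\sum_{j\in\Z}\Gamma_j$. This series converges in norm by \eqref{E:norm}. The map $\LL$ is norm-continuous, and $|x(y)-x(z)|^2\sum_{|j|\leq J}H_{k+j}$ increases to $1$ almost everywhere as $J\to\infty$. Therefore $\LL\Gamma$ has kernel $\langle F(y),F(z)\rangle$.

To estimate $\tr_I(\Gamma_j)$, divide the indices $k$ into residue classes modulo $\nu_j=\lceil4(|j|+1)/\epsilon\rceil$. Within one class, \eqref{E:cross} gives
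\[
\sum_{k\neq l}\tr(T_{k,j}T_{l,j})\leq C2^{-\epsilon\nu_j}4^jm\leq C4^{-|j|}m .
\]
Applying Lemma \ref{L:sum} and \eqref{E:norm} to each class, we get
\[
\tr_I(\Gamma_j)\leq C\nu_j\big(2^{-\epsilon|j|}I+2^{-|j|}\sqrt{Im}\big).
\]
The sum of the right side over $j\in\Z$ is at most $C(I+\sqrt{Im})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT:main}]
By Lemma \ref{L:cutoff}(a), Proposition \ref{P:commutator}, and Lemmas \ref{L:x} and \ref{L:Gamma},
\[
\epsilon^2m\leq-Q(F)\leq C\tr_I(\Gamma)\leq C\big(I+\sqrt{Im}\big).
\]
It follows that $m\leq CI$, and so $b_1(\Sigma)\leq C\Ind(\Sigma)$ by \eqref{E:m}.
\end{proof}

\section{Examples}
\label{S:examples}

\subsection{Verifying the curvature condition}

Let $N,e_1,\ldots,e_n$ and $s_i$ be as in \eqref{E:R}, with $\sum_is_i^2=1$. Write $K_{ij}=\sec(e_i\wedge e_j)$ and $K_{iN}=\sec(e_i\wedge N)$.

\begin{lemma}
\label{L:Rick}
If $n\geq3$ and $\Ric_k>0$ for some $k\leq(n+1)/2$, then $\RR>0$.
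\end{lemma}
\begin{proof}
Let $v,v_1,\ldots,v_n$ be orthonormal, and let $t_j\geq0$ satisfy $\sum_jt_j\geq k\max_jt_j>0$. Then $\sum_jt_j\sec(v\wedge v_j)>0$. Indeed, a positive multiple of $(t_j)$ lies in the polytope $\{t\in[0,1]^n\mid\sum_jt_j=k\}$, whose vertices have $k$ entries equal to $1$ and all others equal to $0$.

Put $t_{ij}=(s_i+s_j)^2/(s_i^2+s_j^2)\in[1,2]$, with $t_{ij}=1$ if $s_i=s_j=0$. Then
\[
\RR=\sum_is_i^2\Big(K_{iN}+\sum_{j\neq i}t_{ij}K_{ij}\Big)+\sum_is_i^2\Big(\sum_{j\neq i}K_{jN}\Big).
\]
The first bracket has $n$ weights in $[1,2]$, whose sum is at least $(n+1)/2$ times the largest one. The second has $n-1\geq(n+1)/2$ equal weights. So both are positive.
\end{proof}

Suppose now that $M$ is isometrically immersed in $\R^d$, with second fundamental form $\II$. For a unit vector $X\perp N$, the $\ACS$ quantity of \cite{ACS18,GMR} is
\begin{equation}
\label{E:ACS}
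\ACS(X,N)=\sum_{j=1}^n\Big(|\II(e_j,X)|^2+|\II(e_j,N)|^2-R(e_j,X,e_j,X)\Big)-\Ric(N,N),
\end{equation}
where the sign of the curvature tensor is such that $R(e_i,e_j,e_i,e_j)=K_{ij}$.

\begin{lemma}
\label{L:ACS}
For any isometric immersion $M\to\R^d$, one has $\RR\geq-\sum_is_i^2\ACS(e_i,N)$.
\end{lemma}
\begin{proof}
Write $\II_{ij}=\II(e_i,e_j)$. From \eqref{E:R}, \eqref{E:ACS}, and the Gauss equation,
\begin{align*}
\RR+\sum_is_i^2\ACS(e_i,N)&\geq\sum_{i\neq j}s_is_jK_{ij}+\sum_{i,j}s_i^2|\II_{ij}|^2\\
&=\Big|\sum_is_i\II_{ii}\Big|^2+\sum_{i<j}(s_i-s_j)^2|\II_{ij}|^2\geq0.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT:examples}]
In case (a), $\RR\geq\Ric(N,N)>0$. Cases (b) and (c) follow from Lemmas \ref{L:Rick} and \ref{L:ACS}. On a small $C^2$-neighbourhood of $g$, the minimum of $\RR$ and the volume are bounded away from zero, while $|\sec|$ and the diameter are bounded above. By Cheeger's lemma \cite{Cheeger70}, these bounds give a positive lower bound for the injectivity radius. So Theorem \ref{MT:main} applies with a single value of $\Lambda$.
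\end{proof}

\subsection{Remarks about the examples}

Case (a) of Theorem \ref{MT:examples} includes all normal homogeneous spaces of compact semi-simple groups, of dimension at least four. Among them are the real and complex projective spaces and Grassmannians, $\operatorname{SO}(k)$, and $\operatorname{SU}(k)$ for $k\geq18$, which are not covered by the robust bound of \cite{GMR}. Case (c) includes all examples of \cite{GMR} and, by \cite{Chen26}, all minimal isoparametric hypersurfaces of spheres with four principal curvatures and multiplicities at least $4$.

The condition $\RR>0$ does not imply $\Ric>0$. For instance, it holds on $S^1\times S^n$: both terms in \eqref{E:R} are non-negative, the first vanishes only if $N$ is tangent to $S^1$, and then the second is positive. So Theorem \ref{MT:main} also applies to some manifolds that carry no metric of positive Ricci curvature.

\section{The role of the hypotheses}
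\label{S:limits}

\subsection{Positive Ricci curvature}

The following example is included to show that $\RR>0$ cannot be replaced with $\Ric>0$. It is in the spirit of \cite{MRS}, and its ingredients are known: a surgery of the type used by Sha-Yang \cite{SY91} and Anderson \cite{Anderson90}, a deformation as in B\"ar-Hanke \cite{BH22}, and a theorem of Brooks \cite{Brooks86}.

\begin{proposition}
\label{P:Ricci}
For every $n\geq3$ there is a closed $(M^{n+1},g)$ with $\Ric>0$, and a sequence of closed, connected, two-sided, totally geodesic immersed hypersurfaces $\Sigma_i\to M$ with $\Ind(\Sigma_i)=1$ and $b_1(\Sigma_i)\to\infty$.
\end{proposition}
\begin{proof}
\emph{Step 1.} Fix seven disjoint congruent closed caps in the unit sphere $S^n$. On each of them, write the metric as $(1-r^2)^{-1}dr^2+r^2g_{S^{n-1}}$, $r\leq3r_1$. Fix a smooth non-increasing function $\eta$, equal to $1$ on $[0,r_1]$ and to $0$ on $[2r_1,\infty)$. For $0<a<r_1$, let $\Omega\subset S^n$ be the complement of the seven discs $\{r<a\}$, and let
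\[
\phi(r)=(n-2)a^{n-2}\int_a^rt^{1-n}\eta(t)\,dt,
\]
extended to $\Omega$ as a constant outside the caps. Let $h$ be the metric on $\Omega$ that equals $((1-r^2)\phi)^{-1}dr^2+r^2g_{S^{n-1}}$ for $r\leq2r_1$, is round outside the caps, and is interpolated by a fixed cut-off function in between. Since $\phi$ has a simple zero at $r=a$, for a suitable period of $\theta$ the metric $g_0=h+\phi\,d\theta^2$ is smooth on the closed manifold $M$ obtained from $\Omega\times S^1$ by collapsing the circles over $\partial\Omega$.

By the warped product formulas, $\partial_\theta$ is an eigenvector of $\Ric_{g_0}$. Its eigenvalue is zero outside the caps, and in the caps it is
\[
\tfrac12r\phi'-\tfrac12(1-r^2)r^{1-n}(r^{n-1}\phi')'\geq\tfrac12r\phi'\geq0 .
\]
For $r\leq r_1$ we have $\phi=1-(a/r)^{n-2}$. There the other eigenvalues are $\frac12r\phi'+(n-1)\phi$ and $r\phi'+(n-1)\phi$, and $\scal_h=(n-1)(r\phi'+n\phi)$. On the rest of $\Omega$, as $a\to0$, $\phi$ tends smoothly to $1$ and $h$ to the round metric. So for small $a$ we have $\scal_h>0$ and $\Ric_{g_0}\geq0$, and the only null directions of $\Ric_{g_0}$ are those of $\partial_\theta$ at some points outside $\{r\leq r_1\}$, where $d\phi=0$.

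Solving a Poisson equation, choose a function $\psi$ on $M$, independent of $\theta$, with $\Delta\psi<0$ outside $\{r<r_1\}$. The derivative of the Ricci tensor of $e^{2t\psi}g_0$ at $t=0$ is $-(n-1)\operatorname{Hess}\psi-(\Delta\psi)g_0$. It is positive in the null directions, since $\operatorname{Hess}\psi(\partial_\theta,\partial_\theta)=\frac12\langle d\phi,d\psi\rangle=0$ there. Thus $g_1=e^{2t\psi}g_0$ has $\Ric>0$ for small $t>0$.

The fixed set $\Sigma$ of the isometry $\theta\mapsto-\theta$ is totally geodesic, and it is two-sided because it separates $M$. It is the double of $\Omega$, so $\pi_1(\Sigma)$ is free of rank six. For small $t$, its induced metric $h_1$ has positive scalar curvature.

\emph{Step 2.} Given $\mu>0$, we deform $g_1$ so that $\Ric(N,N)=\mu$ along $\Sigma$. Let $z$ be the signed distance to $\Sigma$, and put
\[
\sigma=\frac{\scal_{h_1}+\mu}{n}>0,\qquad P=\Ric_{g_1}|_{T\Sigma}-\sigma h_1 .
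\]
By the Gauss and Codazzi equations, $\Ric_{g_1}-P-(\tr P)\,dz^2=\sigma h_1+\mu\,dz^2$ along $\Sigma$. Fix a smooth $\beta_0:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\gamma>0$, let $\beta(z)=\beta_0(\log|z|/\log\gamma)$, with $\beta(0)=1$, and $\xi(z)=z^2\beta(z)$. In Fermi coordinates, set $g=g_1+\xi(z)P$. As $\gamma\to0$, the functions $\xi$, $\xi'$, and $\xi''-2\beta$ tend uniformly to zero. Hence $g=g_1$ for $|z|\geq\gamma$, while for $|z|\leq\gamma$,
\begin{align*}
\Ric_g&=\Ric_{g_1}-\tfrac12\xi''\big(P+(\tr P)\,dz^2\big)+o(1)\\
&=(1-\beta)\Ric_{g_1}+\beta\,(\sigma h_1+\mu\,dz^2)+o(1),
\end{align*}
with no error at $z=0$. So for small $\gamma$ we have $\Ric_g>0$. The hypersurface $\Sigma$ is still totally geodesic with induced metric $h_1$, and its Jacobi operator is $-\Delta_{h_1}-\mu$.

\emph{Step 3.} The group $\pi_1(\Sigma)$ maps onto $\operatorname{SL}_3(\Z)$, which has Kazhdan's property (T). By \cite{Brooks86}, the finite covers of a closed manifold that come from finite quotients of a fixed property (T) quotient of its fundamental group have first non-zero Laplace eigenvalue bounded away from zero. Let $\Sigma_i$ be the covers of $(\Sigma,h_1)$ with deck groups $\operatorname{SL}_3(\Z/p_i)$, for primes $p_i\to\infty$, and choose $\mu$ below this bound. Then $\Ind(\Sigma_i)=1$, whereas $b_1(\Sigma_i)=1+5|\operatorname{SL}_3(\Z/p_i)|$.
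\end{proof}

\subsection{One-sided hypersurfaces}

\begin{remark}
\label{R:onesided}
Theorem \ref{MT:main} fails for one-sided hypersurfaces. An area-minimizing representative of the non-zero class in $H_2(L(4,1);\Z/2)$, for the round lens space $L(4,1)$, has a smooth, stable, non-orientable component $\Sigma_0$. It is not a projective plane, because $L(4,1)$ has no $\R P^3$ summand, and so $b_1(\Sigma_0)\geq1$. For $k\geq2$, the hypersurface $\Sigma_0\times S^k$ is then stable in $L(4,1)\times S^k$, which has $\sec\geq0$ and $\Ric>0$.
\end{remark}

In case (c) of Theorem \ref{MT:examples} this does not happen. The proof uses the virtual immersions of \cite{MR20}, constructed by a device that goes back to Narasimhan-Ramanan \cite{NR61}.

\begin{proposition}
\label{P:onesided}
Let $u:(M,g)\to\R^d$ be an isometric immersion with $\ACS<0$, and let $D=d+2d^2(d-1)$. For every smooth $g'$ in a $C^2$-neighbourhood of $g$, every closed immersed minimal hypersurface $\Sigma\to(M,g')$ satisfies $\Ind(\Sigma)\geq\binom D2^{-1}b_1(\Sigma)$.
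\end{proposition}
\begin{proof}
Let $\nabla'$ be the Levi-Civita connection of $g'$. For small $t>0$, let $T$ be the positive $g$-symmetric endomorphism of $TM$ with $g(T\cdot,T\cdot)=g'-2td(d-1)g$. Given smooth functions $f_{abc}$ with $|f_{abc}|<t$, let $\theta=(\theta_1,\ldots,\theta_D)$ consist of the one-forms $du_a\circ T$, and of the real and imaginary parts of
\[
\sqrt{t\pm f_{abc}}\;e^{\pm iu_c}(du_a+i\,du_b),\qquad 1\leq a<b\leq d,\quad 1\leq c\leq d .
\]
Then $\sum_r\theta_r^2=g'$, so $\theta:(TM,g')\to\R^D$ is isometric on each fiber. Moreover,
\[
\sum_r\theta_r\wedge\nabla'_X\theta_r=\alpha(X)-4\sum_{a<b}\sum_cf_{abc}\,du_c(X)\,du_a\wedge du_b,
\]
where $\alpha$ does not depend on the $f_{abc}$, and vanishes if $g'=g$. For fixed $t$, it tends to zero in $C^1$ as $g'\to g$ in $C^2$. So for $g'$ near $g$ we may take $f_{abc}=\frac14\alpha(\nabla u_c)(\nabla u_a,\nabla u_b)$, with gradients taken in $g$, and this makes the right side vanish. Since $\sum_r\theta_r^2$ is parallel, it follows that $\II'(X,Y)=(\nabla'_X\theta)(Y)$ is orthogonal to the image of $\theta$. If we first take $t$ small, and then $g'$ close to $g$, then $\theta$ is $C^1$-close to $(du,0)$. So the quantity $\ACS'$, defined by \eqref{E:ACS} using $g'$ and $\II'$, is negative.

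The rest is the argument of \cite{ACS18,MR20}. Let $\omega\neq0$ be a harmonic one-form on $\Sigma$, viewed as a vector field. Let $N$ be a local unit normal, and put $\Phi=\theta(\omega)\wedge\theta(N)\in\bigwedge^2\R^D$. The $\binom D2$ normal fields $\Phi_{rs}N$ do not depend on the sign of $N$. We have $|\Phi|=|\omega|$ and
\[
|\nabla\Phi|^2=|\nabla\omega|^2-|A\omega|^2+|A|^2|\omega|^2+\sum_j\big(|\II'(e_j,\omega)|^2+|\omega|^2|\II'(e_j,N)|^2\big).
\]
By the Bochner formula and the Gauss equation, the second variations of these fields add up to $\int|\omega|^2\ACS'(\omega/|\omega|,N)<0$. So they are not all orthogonal to the negative eigenspaces of the Jacobi operator. They depend linearly on $\omega$, and therefore $b_1(\Sigma)\leq\binom D2\Ind(\Sigma)$.
\end{proof}

\end{document}
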